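\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, amsfonts}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\VC}{VCdim}
\DeclareMathOperator{\spn}{span}

\title{A proof of Frankl's conjecture on Sperner families\\ with bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

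\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
In 1989, Frankl conjectured that $\binom{n}{d}$ is the maximum size of a Sperner family on $n\ge2d$ points whose VC-dimension is at most $d$. This was known for $d\le3$, and Ge, Wang, Xu and Zhang recently proved it for $n\ge d^{10}2^{5d-10}$. We prove the conjecture for all $d\ge1$ and all $n\ge2d$, and show that $\binom{[n]}{d}$ and $\binom{[n]}{n-d}$ are the only extremal families throughout this range. Both statements follow from a weighted inequality for the sets shattered by an arbitrary Sperner family.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $[n]=\{1,\ldots,n\}$. The family $\binom{[n]}{k}$ of all $k$-element subsets of $[n]$, where $0\le k\le n$, is called a \emph{complete layer}. A \emph{Sperner family} is a family $\cF\subseteq2^{[n]}$ whose members are pairwise incomparable under inclusion. Complete layers are the basic examples, and by Sperner's theorem~\cite{Sperner1928} no Sperner family is larger than the largest of them.

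A \emph{trace} of $\cF$ on a set $S\subseteq[n]$ is a set of the form $F\cap S$ with $F\in\cF$. The set $S$ is \emph{shattered} by $\cF$ if all its subsets occur as traces. We denote the family of shattered sets by $\Sh(\cF)$, and the maximum size of a shattered set, the \emph{VC-dimension} of $\cF$, by $\VC(\cF)$. By the Sauer--Shelah lemma~\cite{Sauer1972,Shelah1972,VC1971}, the condition $\VC(\cF)\le d$ forces $|\cF|\le\sum_{j=0}^{d}\binom{n}{j}$, and Pajor~\cite{Pajor1985} refined this to $|\cF|\le|\Sh(\cF)|$. For uniform families, the method of Frankl and Pach~\cite{FranklPach1984} lowers the bound to $\binom{n}{d}$ when $n\ge2d$, and Zhao and Ge~\cite{ZhaoGe2026} recently determined when equality holds. Frankl~\cite{Frankl1989} conjectured that uniformity can be weakened to the Sperner property.

\begin{conj}[\cite{Frankl1989}]\label{conj:frankl}
If $n\ge2d\ge2$, then a Sperner family $\cF\subseteq2^{[n]}$ with $\VC(\cF)\le d$ has at most $\binom{n}{d}$ members.
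\end{conj}

The cases $n=2d$ and $n=2d+1$ follow from Sperner's theorem. The conjecture was verified for $d\le2$ by Frankl~\cite{Frankl1989} and for $d=3$ by Anstee and Sali~\cite{AnsteeSali1997}; see also the survey~\cite[Section~9.2]{LiMaRong2025}. Heged\H{u}s and R\'onyai~\cite{HegedusRonyai2017} confirmed it for families whose characteristic vectors satisfy a linear equation with positive coefficients. Ge, Xu and Zhao~\cite{GeXuZhao2026} obtained the bound and its equality cases under the stronger hypothesis that $|A\setminus B|\le d$ for all $A,B\in\cF$. The best general result is due to Ge, Wang, Xu and Zhang~\cite{GWXZ2026}, who proved the conjecture and found the extremal families for $d\ge3$ and $n\ge d^{10}\cdot2^{5d-10}$. They left the full range $n\ge2d$ as the main open problem.

We settle the conjecture completely, together with the case of equality.

\begin{theorem}\label{thm:main}
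Let $d\ge1$ and $n\ge2d$. If $\cF\subseteq2^{[n]}$ is a Sperner family with $\VC(\cF)\le d$, then
\[
|\cF|\le\binom{n}{d}.
\]
The families attaining this bound are exactly $\binom{[n]}{d}$ and $\binom{[n]}{n-d}$.
\end{theorem}

Theorem~\ref{thm:main} is deduced from the following counterpart of Pajor's inequality, which makes no assumption on the VC-dimension.

\begin{theorem}\label{thm:weighted}
Let $0\le t<n$ be integers, and put $w(S)=1-\frac{|S|}{n-t}$ for $S\subseteq[n]$. Every nonempty Sperner family $\cF\subseteq2^{[n]}$ satisfies
\begin{equation}\label{eq:weighted}
|\cF|\le\binom{n}{t}+\sum_{\substack{S\in\Sh(\cF)\\|S|>t}}w(S)-\sum_{\substack{S\notin\Sh(\cF)\\|S|\le t}}w(S).
\end{equation}
If $t\ge1$ and $\cF$ is not a complete layer, then the inequality is strict.
\end{theorem}

The choice $t=\lfloor n/2\rfloor$ recovers Sperner's theorem. Other choices give two quantitative forms of Conjecture~\ref{conj:frankl}.

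\begin{cor}\label{cor:quantitative}
Let $d\ge1$, and let $\cF\subseteq2^{[n]}$ be a nonempty Sperner family.
\begin{enumerate}[(i)]
\item If $n\ge2d$, $\VC(\cF)\le d$, and $u$ sets of size at most $d$ are not shattered by $\cF$, then $|\cF|\le\binom{n}{d}-\frac{n-2d+1}{n-d+1}\,u$.
\item If $n\ge2d+2$ and $|\cF|=\binom{n}{d}+m$, then $\cF$ shatters at least $\frac{n-d}{n-2d-1}\,m$ sets of size greater than $d$. This is attained by $\binom{[n]}{d+1}$.
\end{enumerate}
\end{cor}

The argument also allows inclusions between sets of nearby sizes. We call $\cF$ \emph{$r$-thin} if $|B\setminus A|<r$ whenever $A,B\in\cF$ and $A\subseteq B$. Thus the $1$-thin families are the Sperner families.

\begin{theorem}\label{thm:thin}
Let $1\le r\le d$ and $n\ge2d-r+1$. If $\cF\subseteq2^{[n]}$ is $r$-thin and $\VC(\cF)\le d$, then
\[
|\cF|\le\sum_{j=d-r+1}^{d}\binom{n}{j}.
\]
This bound is attained by $\bigcup_{j=d-r+1}^{d}\binom{[n]}{j}$.
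\end{theorem}

\begin{rmk}\label{rem:open}
Friedl, Heged\H{u}s and R\'onyai~\cite{FHR2007} proved this bound for families contained in $r$ consecutive layers, all of which are $r$-thin. A more general conjecture of Frankl, discussed in~\cite{FHR2007}, asks for it whenever $\cF$ contains no chain of $r+1$ sets. We do not settle that conjecture for $r\ge2$, nor the shadow version of Conjecture~\ref{conj:frankl} proposed in~\cite[Conjecture~4.1]{ZhaoGe2026}.
\end{rmk}

The proof in~\cite{GWXZ2026} averages a weighted count of shattered sets over restrictions to at most $2d-1$ coordinates, and it needs $n$ to be large in order to absorb error terms. We keep from that paper the idea of weighting shattered sets by their size, but we work with polynomials on the whole cube, and no error terms arise. Three ingredients have precedents. The use of missing traces to rewrite monomials comes from the algebraic proofs of the Sauer--Shelah lemma~\cite{FranklPach1983,Smolensky1997}; see also~\cite{ARS2002}. Sharpening a dimension bound by finding additional independent polynomials is the method of Blokhuis~\cite{Blokhuis1984} and of Alon, Babai and Suzuki~\cite{ABS1991}. Counting the basis polynomials that involve each variable parallels Pabbaraju's algebraic bound~\cite{Pabbaraju2026} on the density of one-inclusion graphs, which extends the bound in~\cite{HLW1994}. Our new step is to apply this count to polynomials that \emph{vanish} on $\cF$. The Sperner property provides a basis for them, indexed by distinct sets $G$, in which the polynomial indexed by $G$ uses no variable from $G$.

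\section{Proofs of the main results}\label{sec:proof}

\subsection{Some algebraic tools}\label{subsec:tools}

Let $V$ be the vector space of all functions $2^{[n]}\to\R$. For $i\in[n]$, define $x_i\in V$ by $x_i(A)=1$ if $i\in A$ and $x_i(A)=0$ otherwise. For $S\subseteq[n]$, put
\[
x_S=\prod_{i\in S}x_i,\qquad y_S=\prod_{i\in[n]\setminus S}(1-x_i),\qquad e_S=x_Sy_S.
\]
These are the indicator functions of the supersets of $S$, of the subsets of $S$, and of the single set $S$, respectively. Expanding either $y_S$ or $x_S=\prod_{i\in S}(1-(1-x_i))$ gives
\begin{equation}\label{eq:mobius}
e_S=\sum_{R\supseteq S}(-1)^{|R\setminus S|}x_R=\sum_{R\subseteq S}(-1)^{|S\setminus R|}y_R.
\end{equation}
For $\cA\subseteq2^{[n]}$, let $V(\cA)=\spn\{e_A:A\in\cA\}$ be the space of functions that vanish outside $\cA$. A family is an \emph{upset} if it is closed under taking supersets, and a \emph{downset} if it is closed under taking subsets. We begin with a standard fact.

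\begin{lemma}\label{lem:bases}
If $\cU$ is an upset, then $\{x_S:S\in\cU\}$ is a basis of $V(\cU)$. If $\cD$ is a downset, then $\{y_G:G\in\cD\}$ is a basis of $V(\cD)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bases}]
In both cases the listed functions belong to the space, and they span it by~\eqref{eq:mobius}. Their number equals its dimension.
\end{proof}

In particular, the monomials $x_S$ with $S\subseteq[n]$ form a basis of $V$. For $T\subseteq[n]$, we may therefore define a linear map $\pi_T:V\to V$ by
\[
\pi_T(x_S)=
\begin{cases}
x_S,&\text{if }T\subseteq S,\\
0,&\text{otherwise}.
\end{cases}
\]
Only singletons $T=\{i\}$ are needed for Sperner families. In that case $\pi_T(f)=0$ means that the variable $x_i$ does not appear in the expansion of $f$.

\begin{lemma}\label{lem:projection}
Let $T\subseteq[n]$.
\begin{enumerate}[(i)]
\item If $G\cap T\neq\emptyset$, then $\pi_T(y_G)=0$.
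\item If $A\setminus T=B\setminus T$, then $\pi_T(e_A)=\pm\pi_T(e_B)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:projection}]
Every monomial $x_S$ in the expansion of $y_G$ has $S\cap G=\emptyset$, which gives (i). For (ii), write $e_A=\prod_{i\in A}x_i\prod_{i\notin A}(1-x_i)$ as $u_Av_A$, where $u_A$ collects the factors with $i\in T$ and $v_A$ collects the others. The coefficient of $x_T$ in $u_A$ is $\pm1$, so $\pi_T(e_A)=\pm x_Tv_A$. The same holds for $B$, and $v_A=v_B$.
\end{proof}

For a nonempty family $\cF\subseteq2^{[n]}$, put
\[
P(\cF)=\spn\{x_S:S\in\Sh(\cF)\},\qquad
\cU(\cF)=\{S\subseteq[n]:S\not\subseteq F\text{ for every }F\in\cF\}.
\]
Then $\dim P(\cF)=|\Sh(\cF)|$, and $\cU(\cF)$ is an upset disjoint from $\Sh(\cF)$. It is well known that every function agrees on $\cF$ with an element of $P(\cF)$. We need to choose this element so that two further properties hold.

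\begin{lemma}\label{lem:reduction}
For every nonempty $\cF\subseteq2^{[n]}$, there is a surjective linear map $\rho:V\to P(\cF)$ with the following properties.
\begin{enumerate}[(i)]
\item For every $f\in V$, the functions $f$ and $\rho(f)$ agree on $\cF$.
\item If $f\in V(\cU(\cF))$, then $\rho(f)=0$.
\item For every $T\subseteq[n]$ and $f\in V$, if $\pi_T(f)=0$, then $\pi_T\rho(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We define $\rho(x_S)$ by induction on $|S|$ and extend linearly. If $S\in\Sh(\cF)$, put $\rho(x_S)=x_S$. If $S\in\cU(\cF)$, put $\rho(x_S)=0$; in this case $x_S$ vanishes on $\cF$. For any other $S$, choose a set $B\subseteq S$ that is not a trace of $\cF$ on $S$, and let
\[
q_S=x_B\prod_{i\in S\setminus B}(x_i-1).
\]
We have $q_S(A)\neq0$ only when $A\cap S=B$, so $q_S$ vanishes on $\cF$. Moreover, $x_S-q_S$ is a linear combination of monomials $x_R$ with $R\subsetneq S$. Hence $\rho(x_S-q_S)$ is already defined, and we put $\rho(x_S)=\rho(x_S-q_S)$.

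By induction, $\rho(x_S)$ agrees with $x_S$ on $\cF$, and
\begin{equation}\label{eq:subsets}
\rho(x_S)\in\spn\{x_R:R\subseteq S,\ R\in\Sh(\cF)\}.
\end{equation}
Thus (i) holds and $\rho$ maps into $P(\cF)$. It is surjective because it fixes $P(\cF)$. Property (ii) follows from Lemma~\ref{lem:bases}. Finally, if $\pi_T(f)=0$, then $f$ is a combination of monomials $x_S$ with $T\not\subseteq S$. No subset of such an $S$ contains $T$, so \eqref{eq:subsets} gives (iii).
\end{proof}

\subsection{A comparison family and the proof of Theorem~\ref{thm:main}}\label{subsec:main}

To see what we are aiming for, consider $\cF=\binom{[n]}{d}$ with $n\ge2d$, and let $\cE$ consist of all sets of size less than $d$. Then $|\cE|=|\Sh(\cF)|-|\cF|$, and for each $i\in[n]$ the number of shattered sets containing $i$ equals the number of members of $\cE$ avoiding $i$. The next proposition shows that every Sperner family has such a comparison family, with inequalities in place of these two identities. We state it for $r$-thin families, since the proof is the same. The reader interested only in Theorem~\ref{thm:main} may take $r=1$ throughout.

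\begin{prop}\label{prop:comparison}
Let $1\le r\le n$, and let $\cF\subseteq2^{[n]}$ be a nonempty $r$-thin family. There is a family $\cE\subseteq2^{[n]}$ such that
\begin{equation}\label{eq:size}
|\cE|\le|\Sh(\cF)|-|\cF|
\end{equation}
and, for every $T\in\binom{[n]}{r}$,
\begin{equation}\label{eq:degree}
|\{S\in\Sh(\cF):T\subseteq S\}|\le|\{G\in\cE:G\cap T=\emptyset\}|.
\end{equation}
If $r=1$ and $\cF$ is not a complete layer, then $\cE$ can be chosen so that, in addition, either $\emptyset\notin\cE$ or \eqref{eq:degree} is strict for some $T$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Write $P=P(\cF)$ and $\cU=\cU(\cF)$, and take $\rho$ from Lemma~\ref{lem:reduction}. Let $\cD$ be the family of sets that are contained in some member of $\cF$ and contain no member of $\cF$. This is a downset disjoint from $\cF$. Put
\[
L=\rho(V(\cD))\subseteq P.
\]
By Lemma~\ref{lem:reduction}(i), the restriction map $P\to\R^{\cF}$ is surjective and its kernel contains $L$. Therefore
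\begin{equation}\label{eq:dimension}
\dim L\le|\Sh(\cF)|-|\cF|.
\end{equation}
Lemma~\ref{lem:projection}(ii) and Lemma~\ref{lem:reduction}(iii) also give
\begin{equation}\label{eq:move}
\pi_T\rho(e_A)=\pm\pi_T\rho(e_B)\qquad\text{whenever }A\setminus T=B\setminus T.
\end{equation}

\begin{claim}\label{clm:onto}
For every $T\in\binom{[n]}{r}$, we have $\pi_T(L)=\pi_T(P)$.
\end{claim}

\begin{poc}
Since $\rho$ is surjective, the functions $\rho(e_A)$ with $A\subseteq[n]$ span $P$. So it suffices to show that $\pi_T\rho(e_A)\in\pi_T(L)$ for every $A$. If $A\cup T\in\cU$, then \eqref{eq:move} and Lemma~\ref{lem:reduction}(ii) give
\[
\pi_T\rho(e_A)=\pm\pi_T\rho(e_{A\cup T})=0.
\]
Otherwise $A\cup T\subseteq F$ for some $F\in\cF$. A member $F'\in\cF$ with $F'\subseteq A\setminus T$ would satisfy $F'\subseteq F$ and $T\subseteq F\setminus F'$, which is impossible because $\cF$ is $r$-thin. Hence $A\setminus T\in\cD$, and \eqref{eq:move} gives $\pi_T\rho(e_A)=\pm\pi_T\rho(e_{A\setminus T})\in\pi_T(L)$.
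\end{poc}

Let $(g_G)_{G\in\cD}$ be any basis of $V(\cD)$ such that
\begin{equation}\label{eq:avoid}
\pi_T\rho(g_G)=0\qquad\text{whenever }G\cap T\neq\emptyset.
\end{equation}
By Lemma~\ref{lem:bases}, Lemma~\ref{lem:projection}(i) and Lemma~\ref{lem:reduction}(iii), one such basis is given by $g_G=y_G$. The functions $\rho(g_G)$ span $L$, so we can choose $\cE\subseteq\cD$ such that $(\rho(g_G))_{G\in\cE}$ is a basis of $L$. Then \eqref{eq:size} follows from \eqref{eq:dimension}.

Fix $T\in\binom{[n]}{r}$. The dimension of $\pi_T(P)$ is the left side of \eqref{eq:degree}. By Claim~\ref{clm:onto} and \eqref{eq:avoid}, this space is spanned by the functions
\begin{equation}\label{eq:spanning}
\pi_T\rho(g_G),\qquad G\in\cE,\quad G\cap T=\emptyset.
\end{equation}
This proves \eqref{eq:degree}.

Now suppose that $r=1$ and that $\cF$ is not a complete layer. We obtain the last assertion by changing one basis function.

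\begin{claim}\label{clm:edge}
There are $G_0\in\cD$ and $j\in[n]\setminus G_0$ such that $G_0\cup\{j\}\in\cU$.
\end{claim}

\begin{poc}
Let $k$ be the largest size of a member of $\cF$. A Sperner family containing $\binom{[n]}{k}$ equals $\binom{[n]}{k}$, so some $k$-element set is not in $\cF$. Any two $k$-element sets are joined by a sequence of exchanges of single elements. Hence there are $F\in\cF$ of size $k$, $i\in F$ and $j\notin F$ such that $(F\setminus\{i\})\cup\{j\}\notin\cF$. Put $G_0=F\setminus\{i\}$. Then $G_0\in\cD$ because $\cF$ is Sperner, and $G_0\cup\{j\}\in\cU$ by the maximality of $k$.
\end{poc}

By \eqref{eq:mobius}, the expansion of $e_{G_0}$ in the basis $(y_G)_{G\in\cD}$ has coefficient $\pm1$ at $y_\emptyset$. So we get another basis of $V(\cD)$ by taking $g_\emptyset=e_{G_0}$ and $g_G=y_G$ for $G\neq\emptyset$. It satisfies \eqref{eq:avoid}, which places no condition on $g_\emptyset$. Choose $\cE$ as above for this basis. By \eqref{eq:move} and Lemma~\ref{lem:reduction}(ii),
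\[
\pi_{\{j\}}\rho(g_\emptyset)=\pm\pi_{\{j\}}\rho(e_{G_0\cup\{j\}})=0.
\]
Thus, if $\emptyset\in\cE$, then one of the functions in \eqref{eq:spanning} is zero for $T=\{j\}$, and \eqref{eq:degree} is strict for this $T$.
\end{proof}

The members of $\cE$ are distinct sets, so at most $\binom{n}{j}$ of them have size $j$. Combining this with \eqref{eq:degree} gives a lower bound on $|\cE|$, and hence an upper bound on $|\cF|$.

\begin{prop}\label{prop:count}
Let $1\le r\le n$ and $0\le t<n$, and put $\tau=\binom{n-t}{r}$. Every nonempty $r$-thin family $\cF\subseteq2^{[n]}$ satisfies
\begin{equation}\label{eq:count}
\tau|\cF|\le\sum_{S\in\Sh(\cF)}\left(\tau-\binom{|S|}{r}\right)+\sum_{j=0}^{t-1}\binom{n}{j}\left(\binom{n-j}{r}-\tau\right).
\end{equation}
If $r=1$, $t\ge1$ and $\cF$ is not a complete layer, then the inequality is strict.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
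Take $\cE$ from Proposition~\ref{prop:comparison}. Summing \eqref{eq:degree} over all $T\in\binom{[n]}{r}$, we obtain
\begin{equation}\label{eq:sum}
\sum_{S\in\Sh(\cF)}\binom{|S|}{r}\le\sum_{G\in\cE}\binom{n-|G|}{r}.
\end{equation}
The difference $\binom{n-|G|}{r}-\tau$ is nonnegative when $|G|<t$ and nonpositive when $|G|\ge t$. Therefore
\begin{equation}\label{eq:greedy}
\sum_{G\in\cE}\binom{n-|G|}{r}\le\tau|\cE|+\sum_{j=0}^{t-1}\binom{n}{j}\left(\binom{n-j}{r}-\tau\right).
\end{equation}
By \eqref{eq:size}, we have $\tau|\cE|\le\tau|\Sh(\cF)|-\tau|\cF|$. Together with \eqref{eq:sum} and \eqref{eq:greedy}, this gives \eqref{eq:count}.

Suppose that $r=1$, $t\ge1$ and $\cF$ is not a complete layer, and choose $\cE$ as in the last assertion of Proposition~\ref{prop:comparison}. If \eqref{eq:degree} is strict for some $T$, then \eqref{eq:sum} is strict. Otherwise $\emptyset\notin\cE$. Then \eqref{eq:greedy} remains true without the term $j=0$, which equals $t>0$, so \eqref{eq:greedy} is strict.
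\end{proof}

It remains to evaluate the right side of \eqref{eq:count}.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Apply Proposition~\ref{prop:count} with $r=1$ and divide by $\tau=n-t>0$. This gives
\begin{equation}\label{eq:rone}
|\cF|\le\sum_{S\in\Sh(\cF)}w(S)+\frac{1}{n-t}\sum_{j=0}^{t}(t-j)\binom{n}{j},
\end{equation}
with strict inequality if $t\ge1$ and $\cF$ is not a complete layer. Since $j\binom{n}{j}=(n-j+1)\binom{n}{j-1}$ for $j\ge1$, the sum $\sum_{j=0}^{t}(n-2j)\binom{n}{j}$ telescopes to $(n-t)\binom{n}{t}$. Hence
\[
\sum_{|S|\le t}w(S)+\frac{1}{n-t}\sum_{j=0}^{t}(t-j)\binom{n}{j}
=\frac{1}{n-t}\sum_{j=0}^{t}(n-2j)\binom{n}{j}=\binom{n}{t}.
\]
So the right side of \eqref{eq:rone} equals $\binom{n}{t}+\sum_{S\in\Sh(\cF)}w(S)-\sum_{|S|\le t}w(S)$, which is the right side of \eqref{eq:weighted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\cF$ is nonempty. Apply Theorem~\ref{thm:weighted} with $t=d$. The first sum in \eqref{eq:weighted} is empty because $\VC(\cF)\le d$. Every term of the second sum is nonnegative, because $|S|\le d\le n-d$. Hence $|\cF|\le\binom{n}{d}$.

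If $|\cF|=\binom{n}{d}$, then \eqref{eq:weighted} is not strict, so $\cF=\binom{[n]}{k}$ for some $k$. From $\binom{n}{k}=\binom{n}{d}$ we get $k\in\{d,n-d\}$. Conversely, a set shattered by $\binom{[n]}{k}$ lies inside one member and is disjoint from a member, so it has size at most $\min(k,n-k)$. Thus $\binom{[n]}{d}$ and $\binom{[n]}{n-d}$ both satisfy the hypotheses and attain the bound.
\end{proof}

\subsection{Proofs of Corollary~\ref{cor:quantitative} and Theorem~\ref{thm:thin}}\label{subsec:further}

\begin{proof}[Proof of Corollary~\ref{cor:quantitative}]
For (i), apply Theorem~\ref{thm:weighted} with $t=d-1$, and put $c=\frac{n-2d+1}{n-d+1}$. Sets of size $d$ have weight $c$, and smaller sets have larger weight. Since no set of size greater than $d$ is shattered,
\[
|\cF|\le\binom{n}{d-1}+c\binom{n}{d}-\sum_{\substack{S\notin\Sh(\cF)\\|S|\le d}}w(S)\le\binom{n}{d}-cu,
\]
where we used $\binom{n}{d-1}=(1-c)\binom{n}{d}$.

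For (ii), apply Theorem~\ref{thm:weighted} with $t=d$. Sets of size at most $d$ have nonnegative weight, and larger sets have weight at most $\frac{n-2d-1}{n-d}$. If $N$ sets of size greater than $d$ are shattered, it follows that $m\le\frac{n-2d-1}{n-d}N$. For $\cF=\binom{[n]}{d+1}$, we have $N=\binom{n}{d+1}$ and $m=\binom{n}{d+1}-\binom{n}{d}=\frac{n-2d-1}{n-d}N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We may assume that $\cF$ is nonempty. Apply Proposition~\ref{prop:count} with $t=d-r+1$. The assumption on $n$ says that $n-t\ge d$, so $\tau\ge\binom{d}{r}\ge1$. In particular, $\tau-\binom{|S|}{r}\ge0$ whenever $|S|\le d$, and we may extend the first sum in \eqref{eq:count} to all sets of size at most $d$. This gives
\[
\tau|\cF|\le\tau\sum_{j=d-r+1}^{d}\binom{n}{j}-\sum_{j=r}^{d}\binom{n}{j}\binom{j}{r}+\sum_{j=0}^{d-r}\binom{n}{j}\binom{n-j}{r}.
\]
The last two sums cancel, since $\binom{n}{j}\binom{n-j}{r}=\binom{n}{j+r}\binom{j+r}{r}$. Dividing by $\tau$ proves the bound. Finally, $\bigcup_{j=d-r+1}^{d}\binom{[n]}{j}$ is $r$-thin, and its VC-dimension is at most $d$ because none of its members has more than $d$ elements.
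\end{proof}

\end{document}
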